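\documentclass{amsart}
\usepackage[marginratio=1:1]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem*{hypzero}{Hypothesis (H0)}
\newtheorem*{hypone}{Hypothesis (H1)}
\newcommand{\Sc}{\mathbb{S}^1}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Leb}{\mathrm{Leb}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\eps}{\varepsilon}

\title[Statistics of rounded orbits]{Statistics of rounded orbits for almost every expanding map of the circle}
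\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the iteration of an expanding circle map when each step is rounded to a grid of $N$ points. Lanford conjectured that, for a typical map, the rounded dynamics reproduces the absolutely continuous invariant measure at times $\log N\ll k\ll\sqrt N$. We prove this up to time $N^{1/2-\eps}$ for almost every $C^2$ map, in the sense of prevalence, and up to time $N^{1/r-\eps}$ for almost every $C^r$ map. We also show that, for almost every $C^r$ map, every rounded orbit made of at least $N^{\eps}$ distinct points is equidistributed. In particular, so is every cycle of at least that length.
\end{abstract}

\maketitle

\section{Introduction and motivation}

Much of what is believed about chaotic systems was first seen on a computer. A computer, however, iterates a map of a finite set, obtained by rounding at every step. For a hyperbolic system, shadowing provides a true orbit near the computed one, but gives no reason for that orbit to be typical. Whether computed statistics can be trusted is therefore a real question, even for the simplest chaotic maps.

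For $r\ge2$, let $\mathcal E^r$ be the set of $C^r$ maps $f$ of $\Sc=\R/\Z$ with $\min|f'|>1$. Such a map has a unique absolutely continuous invariant probability $\mu_f$. Let $E_N=\frac1N\Z/\Z$, let $\Leb_N$ be the uniform probability on $E_N$, and let $P_N$ be the rounding to the nearest grid point, with ties rounded upwards. The \emph{discretization} of $f$ is
\[
f_N:=P_N\circ f\colon E_N\to E_N .
\]
Its statistics can be completely wrong. If $f(x)=2x$ and $N=2^p$, every orbit is at $0$ after $p$ steps.

On the basis of numerical experiments, Lanford \cite{Lan} proposed that this does not happen for typical maps. His conjecture, taken up in \cite{GM1,GM2}, is that
\begin{equation}\label{lanford}
(f_N^k)_*\Leb_N\longrightarrow\mu_f\qquad\text{as }N\to\infty,\quad \log N\ll k\ll\sqrt N .
\end{equation}
After about $\log N$ steps the rounding errors have reached macroscopic size. After about $\sqrt N$ steps an orbit is expected to close up, as it does for a random mapping of $N$ points; see also \cite{GOY}.

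To our knowledge, \eqref{lanford} has not been established in any part of this range. Guih\'eneuf and Monge \cite{GM1} described $(f_N^k)_*\Leb_N$ precisely for generic $f$, with $k$ fixed and $N\to\infty$. G\'ora and Boyarsky \cite{GB} obtained the correct statistics assuming that the computed orbit fills a fixed fraction of the grid, which is far longer than orbits are expected to be. Correct statistics are also known when independent noise is added at each step \cite{Kif}, but this changes the algorithm. In the opposite direction, discretizations of $C^1$-generic conservative diffeomorphisms have badly behaved statistics \cite{Gui}.

In this paper we prove \eqref{lanford} for typical $C^2$ maps, up to a factor $N^{\eps}$ at the upper end of the range. We understand ``typical'' in the measure-theoretic sense of Hunt, Sauer and Yorke \cite{HSY}.

\begin{definition}\label{prev}
A property holds for \emph{almost every} $f\in\mathcal E^r$ if it fails only inside a Borel set $\mathcal Z\subset\mathcal E^r$ for which there is a compactly supported probability $\PP$ on $C^r(\Sc,\R)$ such that $\PP\{h: f_0+h\in\mathcal Z\}=0$ for every $C^r$ circle map $f_0$.
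\end{definition}

We write $\W$ for the Wasserstein-$1$ distance and $e_k(x):=\frac1k\sum_{s<k}\delta_{f_N^s(x)}$ for the empirical measure of a rounded orbit.

\begin{theorem}\label{main}
Let $r\ge2$ be an integer. For almost every $f\in\mathcal E^r$ and every $\eps>0$, there are $c,C>0$ and $\vartheta\in(0,1)$ such that, for all large $N$ and all $1\le k\le N^{1/r-\eps}$,
\begin{itemize}
\item[(i)] $\W\big((f_N^k)_*\Leb_N,\mu_f\big)\le C\vartheta^k+N^{-c}$;
\item[(ii)] $\int\W(e_k(x),\mu_f)^2\,d\Leb_N(x)\le Ck^{-1}\log N+N^{-c}$;
\item[(iii)] the points $x,f_N(x),\dots,f_N^k(x)$ are distinct for all but $N^{1-c}$ points $x\in E_N$.
\end{itemize}
Furthermore,
\begin{itemize}
\item[(iv)] $\sup\W(e_k(x),\mu_f)\to0$ as $N\to\infty$, where the supremum is over all $x\in E_N$ and all $k\ge N^{\eps}$ such that $x,f_N(x),\dots,f_N^{k-1}(x)$ are distinct.
\end{itemize}
\end{theorem}

For $r=2$, item (i) is Lanford's conjecture for $k\le N^{1/2-\eps}$, with a rate. Item (ii) is the corresponding statement for individual orbits, and (iii) is the lower bound in the $\sqrt N$ law for the closing time. Item (iv) has no upper limit on $k$ and no exceptional initial points. It says that a long computed orbit is reliable for as long as it has not closed up, and that all cycles of length at least $N^\eps$ equidistribute.

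We do not treat the times between $N^{1/2-\eps}$ and $\sqrt N$, nor genericity in the sense of Baire. For $r>2$, our method gives (i)--(iii) only up to $N^{1/r-\eps}$, because a $C^r$ function carries only about $N^{1/r}$ independent bumps of height $1/N$.

The proof follows the scheme by which Lamb, Tenaglia and Turaev \cite{LTT} construct random horseshoes:
\begin{enumerate}
\item prove annealed estimates that are uniform in the initial point;
\item find stopping times from which a small interval grows to full size, and at which the unused noise provides a new trial;
\item iterate these trials by conditioning, and pass to a fixed realization by Fubini's theorem and Borel--Cantelli.
\end{enumerate}
Our problem has no noise, so we extract it from the fine-scale coefficients of $f$. The new difficulty is that this noise is used up: it is available only where the orbit has not been before. The \emph{clean times} of Section 4 play the role that hyperbolic times play in \cite{LTT}. Random multiscale perturbations are a familiar tool in prevalence arguments, see \cite{Tsu}, and recurrence is a known obstacle to perturbing along an orbit, see \cite{KH}.

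The paper is organized as follows. In Section 2 we state two results for a fixed grid and sketch their proof. Section 3 introduces the noise, and Section 4 estimates the effect of returns to places already visited. In Section 5 we show that clean times keep occurring. Sections 6 and 7 prove the results of Section 2, and Section 8 deduces Theorem \ref{main}.

\section{Statement of the results}

\subsection{Hypotheses and main results}
Fix an integer $r\ge2$ and numbers $0<\eps<1/(2r)$ and $1<\lambda<\Lambda$. Fix a $C^\infty$ function $\chi\colon\R\to[0,1]$, equal to $1$ on $[-\frac12,\frac32]$ and supported in $(-1,2)$. For $n\ge2$, consider the random function on the circle
\begin{equation}\label{hn}
h_n(x):=n^{-2}2^{-rn}\sum_{j=0}^{2^n-1}\xi_{n,j}\sum_{i\in\Z}\chi\big(2^n(x+i)-j\big),
\end{equation}
where the \emph{coefficients} $\xi_{n,j}$ are independent and uniform on $[-1,1]$. We call the inner sums \emph{bumps}, and put
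\[
\ell:=2^{-n},\qquad \eta:=n^{-2}\ell^{\,r}.
\]
Each bump is supported in an arc of length $3\ell$, and on each arc of length $\ell$ some bump is identically $1$. We have $|h_n|\le3\eta$ and $\|h_n\|_{C^r}=O(n^{-2})$.

We study $f=g+h_n$, where $g$ is a fixed $C^2$ circle map. The first hypothesis is uniform expansion.

\begin{hypzero}
For every value of the coefficients, the map $G=g+h_n$ satisfies $\lambda\le|G'|\le\Lambda$ and $|G''|\le\Lambda$.
\end{hypzero}

The second ties the scale of the bumps to the grid.

\begin{hypone}
$\frac12N^{-1/r+\eps/2}<\ell\le N^{-1/r+\eps/2}$.
\end{hypone}

Put $K:=\lfloor N^{1/r-\eps}\rfloor$. For large $N$, (H1) gives
\begin{equation}\label{scales}
\eta\le\ell^2,\qquad N^{\eps/2}\le N\eta\le N^{r\eps/2},\qquad K\ell\le N^{-\eps/2}.
\end{equation}

\begin{theorem}\label{thA}
Assume (H0)--(H1). There are $c,C,\vartheta,N_0$, depending only on $r,\eps,\lambda,\Lambda$, such that for $N\ge N_0$, with probability at least $1-N^{-2}$, the map $f=g+h_n$ satisfies items (i)--(iii) of Theorem \ref{main} for all $1\le k\le K$.
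\end{theorem}

\begin{theorem}\label{thB}
Assume (H0)--(H1). Let $\phi\colon\Sc\to\R$ be Lipschitz and $\alpha>0$. There are $N_0$ and integers $k_1=k_1(N)=O(\log N)$, not depending on $g$, such that for $N\ge N_0$, with probability at least $1-N^{-2}$,
\[
\#\big\{x\in E_N:\ |e_{k_1}(x)(\phi)-\mu_f(\phi)|>\alpha\big\}\le N^{r\eps}.
\]
\end{theorem}

\subsection{A sketch of the proof of Theorem \ref{thA}}
We follow a rounded orbit, and reveal a coefficient only when it is needed.
\begin{itemize}
\item At a place not visited before, the orbit receives fresh noise of size $\eta\gg1/N$, which dominates the rounding. After $O(\log N)$ consecutive fresh steps its law is close to $\mu_g$ (Lemma \ref{mix}).
\item Many steps are not fresh, since $K^2\ell$ is large. We assume nothing about such steps. A stretch of them can increase the density of the law of the orbit by the derivative along the stretch (Lemma \ref{transfer}).
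\item If the visited points are not clustered, then the set of orbits that follow them along the stretch is smaller by the same factor (Lemma \ref{cover}). The two effects cancel, and each new stretch has an extra cost.
\item Hence the orbit keeps returning to a state in which its near future is fresh. This in turn prevents clustering, and closes the argument (Proposition \ref{fresh}).
\item Sampling many orbits of the same map turns these annealed estimates into quenched ones (Lemma \ref{sample}).
\end{itemize}

\subsection{Standard facts and notation}
We use the same letter for a circle map and a fixed lift to $\R$. The following facts hold for all $G$ satisfying the bounds in (H0), with constants depending only on $\lambda$ and $\Lambda$; see \cite{Bal,Via}.
\begin{itemize}
\item[(F1)] There is $C_*\ge1$ such that $|DG^s(x)|\le C_*|DG^s(y)|$ whenever $|G^sx-G^sy|\le1$. Consequently, if $|x-y|\,|DG^s(x)|\le1/C_*$, then $|G^sx-G^sy|\le C_*|x-y|\,|DG^s(x)|$.
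\item[(F2)] For a probability density $u$ on $\Sc$, we have $\Var(G_*u)\le\lambda^{-1}\Var u+C$.
\item[(F3)] There is $\vartheta<1$ such that $\|G^s_*u-d\mu_G/dx\|_{L^1}\le C\vartheta^s(1+\Var u)$.
\item[(F4)] For Lipschitz $\phi$ and $\alpha>0$, we have $\Leb\{|\frac1k\sum_{s<k}\phi\circ G^s-\mu_G(\phi)|>\alpha\}\le Ce^{-c'k}$, where $c'>0$ depends also on $\phi$ and $\alpha$.
\end{itemize}
The uniformity in (F3) comes from the proof by cone contraction. The uniformity in (F4) then comes from Gordin's martingale decomposition and Azuma's inequality.

In Sections 3--7, $N$ is large and the positive constants $c,C$ may change from line to line. We set
\[
T:=\Big\lfloor\frac{\eps\log N}{40\log\Lambda}\Big\rfloor,\qquad \omega:=\Lambda^T\asymp N^{\eps/40},\qquad \beta:=\frac{\log\lambda}{\log\Lambda},\qquad \rho:=\ell\omega^2,\qquad \ell_1:=\ell\omega^6 .
\]
Thus $\lambda^T=\omega^\beta$. We fix an integer $H$, independent of $N$, such that
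\begin{equation}\label{H}
\lambda^{HT}=\omega^{\beta H}\ge N\ge1/\eta .
\end{equation}
Finally, put $C_1:=1+4/(\lambda-1)$ and $k_0:=\lfloor\log N/(4\log\Lambda)\rfloor$. By \eqref{scales}, $\eta\Lambda^{k_0}\le N^{-1/2}$. Comparing $f^{k_0}_*\Leb$ with $g^{k_0}_*\Leb$ and using (F3), we get
\begin{equation}\label{fg}
\W(\mu_f,\mu_g)\le N^{-c}.
\end{equation}

\section{Fresh noise}

\subsection{The reference chain}
Let $G_0,G_1,\dots$ be independent copies of $g+h_n$. The \emph{reference chain} on $\frac1N\Z$ is $X_{s+1}=P_N(G_s(X_s))$. We denote its kernel by $Q$. Its paths, like the orbits of $f_N$, are $4\eta$-pseudo-orbits of $g$.

\begin{lemma}\label{tube}
For every starting point and every $\zeta\in\R$,
\[
\PP\big(|X_T-g^T\zeta|\le C_1\eta\big)\le C/|Dg^T(\zeta)| .
\]
\end{lemma}

\begin{proof}
Fix a grid point $y$. If $Q(x,y)>0$, then $|x-g^{-1}y|\le4\eta$. Choose a bump equal to $1$ at all such $x$, and condition on the other coefficients. At these points, $G_s=\bar G+\eta\xi$, with $\xi$ uniform on $[-1,1]$ and $|\bar G'|\ge|g'(g^{-1}y)|-C\eta/\ell$.

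The conditional probability of going from $x$ to $y$ is at most $1/(2N\eta)$, and it vanishes unless $|\bar G(x)-y|\le\eta+1/(2N)$. At most $1+(2N\eta+1)/\min|\bar G'|$ grid points satisfy this inequality. By \eqref{scales},
\[
Q(x,y)\le\frac1{2N\eta},\qquad\sum_xQ(x,y)\le\frac{1+N^{-c}}{|g'(g^{-1}y)|}.
\]

Let $U_s$ be the set of grid points within $C_1\eta$ of $g^s\zeta$. Since $(C_1+4)/\lambda\le C_1$, a point of $U_{s+1}$ can only be reached from $U_s$. Hence $q_s:=\max_{y\in U_s}\PP(X_s=y)$ satisfies $q_1\le1/(2N\eta)$ and $q_{s+1}\le q_s(1+N^{-c})/|g'(g^s\zeta)|$. The lemma follows, since $T=O(\log N)$ and $\#U_T\le CN\eta$.
\end{proof}

\begin{lemma}\label{mix}
Put $s_0:=1+HT+k_0$. Let $\phi\colon\Sc\to\mathbb C$ be $L$-Lipschitz, with $|\phi|\le1\le L$. For every starting point,
\[
|\EE\phi(X_{s_0})-\mu_g(\phi)|\le LN^{-c}.
\]
If $X_0$ has law $\Leb_N$, then $|\EE\phi(X_s)-\mu_g(\phi)|\le C\vartheta^s+LN^{-c}$ for all $s\le s_0$.
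\end{lemma}

\begin{proof}
Consider the unrounded chain $Y_{s+1}=G_s(Y_s)$. Take $Y_0=X_0$ in the first case. In the second, take $Y_0$ uniform on the circle and $X_0=P_N(Y_0)$.

Suppose that $|x-y|\le1/N$. Conditionally on all coefficients but one, $G_s(x)$ and $G_s(y)$ are uniform on intervals of length $2\eta$ whose centres are within $\Lambda/N$. Their laws therefore differ by at most $\Lambda/(2N\eta)$ in total variation. So the two chains can be coupled in such a way that $X_s=P_N(Y_s)$ for all $s\le s_0$, with probability at least $1-N^{-c}$.

Let $s=s_0$ in the first case, and put $j=\min(s,k_0)$. We claim that the law of $Y_{s-j}$ is a mixture of densities of variation at most $C$. In the second case this follows from (F2). In the first, the law of $Y_1$ is a mixture of densities of variation $1/\eta$, and we apply (F2) $HT$ times and use \eqref{H}. Finally, $|Y_s-g^j(Y_{s-j})|\le C\eta\Lambda^{k_0}\le CN^{-1/2}$, and (F3) concludes the proof.
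\end{proof}

\subsection{Exploring the map}\label{explore}
We follow several orbits of $f_N$, one after another. Each starts at an independent point with law $\Leb_N$. Denote the present orbit by $x_0,x_1,\dots$. At \emph{step} $s$, which leads from $x_s$ to $x_{s+1}$, we reveal the coefficients of the bumps whose support contains $x_s$, and declare $x_s$ \emph{visited}. Let $\F_s$ be the information available just before this step. Given $\F_s$, the unrevealed coefficients are still independent and uniform.

Each orbit is abandoned at some stopping time $\sigma$. Its \emph{record} is the list
\[
x_0,\dots,x_\sigma,\ g(x_\sigma),\dots,g^T(x_\sigma).
\]
This is a $4\eta$-pseudo-orbit in which each visited point has at least $T$ successors. When estimating probabilities for the present orbit we let it run forever, but later orbits are conditioned only on what was revealed before time $\sigma$.

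\begin{definition}
Step $s$ is \emph{fresh} if $x_s$ is at distance greater than $3\ell$ from all previously visited points, of this or earlier orbits. Otherwise it is \emph{stale}.
\end{definition}

At a fresh step, the conditional law of $x_{s+1}$ is $Q(x_s,\cdot)$. Thus, from any given time on, the orbit can be coupled with the reference chain so that the two agree as long as the steps are fresh.

\section{Annealed estimates for stale blocks}

\subsection{Clean times and marks}
In this section we fix a moment of the exploration and call it time $0$. Let $V$ be the list formed by the earlier records and by the points of the present orbit visited before time $0$. We assume that
\begin{equation}\label{sparse}
\text{each arc of length $\ell_1$ contains at most $M$ entries of $V$,}
\end{equation}
where $M\ge1$. We also fix an integer $B$, independent of $N$, on which the constants may depend. We write $X\lesssim Y$ for $X\le C(M\log N)^CY$.

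\emph{Block} $b\ge1$ consists of the steps $(b-1)T,\dots,bT-1$. It is stale if one of these steps is stale, and fresh otherwise. For $\zeta\in\R$, put
\[
D_b(\zeta):=|Dg^{bT}(\zeta)|,\qquad \Delta_b:=D_b/D_{b-1}\in[\omega^\beta,\omega],
\]
and, with distances measured on the circle,
\[
d_b(\zeta):=\mathrm{dist}\big(g^{bT}\zeta,\ V\cup\{g^u\zeta:0\le u<bT\}\big).
\]
Since $g$ is expanding,
\begin{equation}\label{lip}
|d_b(\zeta)-d_b(\zeta')|\le2|g^{b'T}\zeta-g^{b'T}\zeta'|\qquad\text{for }b\le b'.
\end{equation}

Lift the orbit to $\R$, and let $z:=\lim g^{-s}(x_s)$ be its shadowing point. Then
\begin{equation}\label{shadow}
|x_s-g^sz|\le(C_1-1)\eta\qquad\text{for all }s\ge0 .
\end{equation}
Put $I:=[x_0-C_1\eta,x_0+C_1\eta]$. Let $b_0$ be the largest $b\ge0$ with $\eta D_b(x_0)\le\rho$, so that $b_0<H$ by \eqref{H}. By (F1) and \eqref{lip}, there is a constant $R>1$, independent of $V$, such that $d_b$ varies by at most $(R-1)\rho$ on $I$ for $1\le b\le b_0$.

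\begin{definition}
Time $0$ is \emph{clean} if $d_b(x_0)>R\rho$ for all $1\le b\le b_0$. A later time is clean if the same holds when it is taken as time $0$. An index $b\ge1$ is \emph{marked} if $d_b(z)\le2R\rho$.
\end{definition}

Being clean depends only on the past, whereas being marked depends on the future.

\begin{lemma}\label{marks}
\begin{itemize}
\item[(a)] If block $b$ is stale, then $b$ is marked. If moreover time $0$ is clean, then $b>b_0$.
\item[(b)] If $a\ge0$ and time $aT$ is not clean, then some index in $(a,a+H)$ is marked.
\end{itemize}
\end{lemma}

\begin{proof}
Let $s$ be a stale step in block $b$, so that $x_s$ is within $3\ell$ of a previously visited point. Follow both pseudo-orbits for $bT-s\le T$ steps. This shows that $x_{bT}$ is within $C\ell\omega$ of $V\cup\{x_0,\dots,x_{bT-1}\}$. By \eqref{shadow}, $d_b(z)\le\rho$. If time $0$ is clean, then $d_b>\rho$ on $I$ for $b\le b_0$, and $z\in I$. This proves (a).

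If time $aT$ is not clean, the condition fails at that time for some $1\le b'<H$. Replacing $x_{aT}$ by $g^{aT}z$ changes the relevant distance by at most $(R-1)\rho$. Replacing $x_u$ by $g^uz$ for $0\le u<aT$ changes it by at most $C_1\eta$. Hence $d_{a+b'}(z)\le2R\rho$.
\end{proof}

We treat two situations together.
\begin{itemize}
\item \emph{Clean start.} Time $0$ is clean, and probabilities are conditional on $\F_0$. We put $I_*=I$, $\nu=\eta$ and $b_*=b_0$.
\item \emph{Uniform start.} Time $0$ is the beginning of a new orbit, and probabilities are conditional on the earlier orbits but not on $x_0$. We put $I_*=[0,1]$, $\nu=1$ and $b_*=0$.
\end{itemize}
Let $\Gamma$ be the set of marked indices greater than $b_*$. In both situations, $\Gamma$ contains the index of every stale block.

\subsection{The law of the shadowing point}
For $A\subset\R$ and an integer $t\ge0$, put
\[
A^t:=\{\zeta:\ |g^{tT}\zeta-g^{tT}\zeta'|\le\eta\text{ for some }\zeta'\in A\}.
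\]

\begin{lemma}\label{transfer}
Let $t\le B$, let $\Sigma\subset\{1,\dots,t\}$, and let $A$ be a $1$-periodic Borel set. Then
\[
\PP\big(z\in A,\text{ and every block }b\le t\text{ with }b\notin\Sigma\text{ is fresh}\big)\le\frac C\nu\int_{I_*\cap A^t}\prod_{b\in\Sigma}\Delta_b(\zeta)\,d\zeta .
\]
\end{lemma}

\begin{proof}
First condition on $\F_0$. Let $\mathcal T(\zeta)$ be the event that the blocks $b\le t$ outside $\Sigma$ are fresh, and that $|x_s-g^s\zeta|\le C_1\eta$ for all $s\le tT$. Conditioning at the beginning of each of these blocks and using Lemma \ref{tube}, we get
\[
\PP(\mathcal T(\zeta))\le C\prod_{b\le t,\ b\notin\Sigma}\Delta_b(\zeta)^{-1}.
\]

On the event in the statement, consider the interval of all $\zeta$ with $|g^{tT}\zeta-g^{tT}z|\le\eta$. It is contained in $I\cap A^t$, and the integral of $D_t$ over it is $2\eta$. By \eqref{shadow}, $\mathcal T(\zeta)$ holds at each of its points. The indicator of the event is therefore at most
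\[
\frac1{2\eta}\int_{I\cap A^t}D_t(\zeta)\,1_{\mathcal T(\zeta)}\,d\zeta .
\]
Taking expectations gives the bound with $I$ and $\eta$ in place of $I_*$ and $\nu$. For a uniform start, average it over $x_0$, using periodicity and $N\eta\ge1$.
\end{proof}

\subsection{Counting the orbits which follow the past}
Put
\[
S_b:=\{\zeta: d_b(\zeta)\le(2R+2C_*)\rho\},\qquad\theta(j):=\omega^{-\min(\beta j,3)} .
\]
A \emph{$b$-interval} is an interval whose image under $g^{bT}$ has length $\rho$. For a set $\Sigma=\{b_1<\dots<b_p\}\subset(b_*,B]$, define
\[
w(\Sigma):=\omega\,w_1\prod_{i=2}^p\theta(b_i-b_{i-1}-1),\qquad
w_1:=\begin{cases}\theta(b_1-b_*-1)&\text{for a clean start,}\\ \omega^{-4}&\text{for a uniform start.}\end{cases}
\]
For a uniform start in which $V$ has at most $M$ entries in total, we may take $w_1:=\rho$ instead.

\begin{lemma}\label{cover}
The set $I_*\cap\bigcap_{b\in\Sigma}S_b$ is covered by a family of $b_p$-intervals $J$ such that
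\[
\frac1\nu\sum_J|J|\,\sup_J\prod_{b\in\Sigma}\Delta_b\lesssim w(\Sigma).
\]
\end{lemma}

\begin{proof}
We begin with a local count. \emph{If $b\le B$ and $|g^{bT}J|\le\ell_1$, then $J\cap S_b$ is covered by $\lesssim1$ $b$-intervals.} Use $y=g^{bT}\zeta$ as a coordinate on $J$. By \eqref{sparse}, at most $2M$ entries of $V$ are close enough to matter, and each contributes an interval of length $O(\rho)$. For each $u<bT$, the function $y\mapsto g^{bT}\zeta-g^u\zeta$ has derivative in $[1-\lambda^{-1},1+\lambda^{-1}]$. It comes close to at most one integer, so it also contributes at most one interval of length $O(\rho)$. This proves the count. If $V$ has at most $M$ entries, the same argument works whenever $|g^{bT}J|\le1/8$.

Next, let $J$ be an $a$-interval and let $a<b\le B$. We claim that $J\cap S_b$ is covered by $b$-intervals $J'$, each meeting $J$, such that
\begin{equation}\label{onestep}
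\sum_{J'}|J'|\sup_{J'}\Delta_b\lesssim\theta(b-a-1)\,|J| .
\end{equation}
If $|g^{bT}J|\le\ell_1$, we need $\lesssim1$ intervals, and by (F1) each satisfies
\[
|J'|\Delta_b\le C|J|\,D_a/D_{b-1}\le C|J|\,\omega^{-\beta(b-a-1)} .
\]
Otherwise, cut $J$ into pieces $J_i$ whose images under $g^{bT}$ have length in $[\ell_1/2,\ell_1]$. Each piece needs $\lesssim1$ intervals, and these satisfy $|J'|\Delta_b\le C|J_i|\,\omega\rho/\ell_1=C|J_i|\,\omega^{-3}$. This proves \eqref{onestep}.

For a clean start, the definition of $b_0$ shows that $I$ is covered by $O(1)$ $b_0$-intervals, of length at most $C\omega\eta$. We then apply \eqref{onestep} successively for $b_1,\dots,b_p$. By (F1), each $\Delta_{b_i}$ varies by a bounded factor over a $b_i$-interval and all its descendants, so the estimates multiply.

For a uniform start, cut $[0,1]$ into pieces whose images under $g^{b_1T}$ have length comparable to $\ell_1$, or to $1/8$ if $V$ has at most $M$ entries. The local count covers $[0,1]\cap S_{b_1}$ by $b_1$-intervals of total length $\lesssim w_1$. We bound $\Delta_{b_1}$ by $\omega$, and apply \eqref{onestep} for $b_2,\dots,b_p$.
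\end{proof}

Let $\mathcal A_\Sigma$ be the event $\Gamma\cap[1,b_p]=\Sigma$. The second part of the next proposition uses a delay: a stale step does not affect the position of the orbit at scale $\rho$ until several blocks later.

\begin{proposition}\label{pattern}
We have $\PP(\mathcal A_\Sigma)\lesssim w(\Sigma)$. If the last $H$ elements of $\Sigma$ are consecutive integers, then $\PP(\mathcal A_\Sigma)\lesssim w(\Sigma)\,\omega\eta/\rho$.
\end{proposition}

\begin{proof}
Let $A:=\bigcap_{b\in\Sigma}\{d_b\le2R\rho\}$. By \eqref{lip}, $A^{b_p}\subset\bigcap_{b\in\Sigma}S_b$. The first bound follows from Lemma \ref{transfer} with $t=b_p$ and Lemma \ref{cover}.

For the second, let $A_t$ be the set of $\zeta'\in A$ for which $t$ is the smallest nonnegative integer with $\eta D_{b_p}(\zeta')\le\rho D_t(\zeta')$. By \eqref{H}, the sets $A_t$ with $b_p-H<t\le b_p$ partition $A$. Minimality gives $D_t/D_{b_p}\le\omega\eta/\rho$ on $A_t$.

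If $\zeta\in(A_t)^t$, then by (F1) we have $|g^{b_pT}\zeta-g^{b_pT}\zeta'|\le C_*\rho$ for some $\zeta'\in A_t$. Hence $\zeta\in S_b$ for all $b\in\Sigma$. Moreover, since $t+1,\dots,b_p\in\Sigma$,
\[
\prod_{b\in\Sigma,\ b\le t}\Delta_b(\zeta)=\frac{D_t(\zeta)}{D_{b_p}(\zeta)}\prod_{b\in\Sigma}\Delta_b(\zeta)\le\frac{C\omega\eta}\rho\prod_{b\in\Sigma}\Delta_b(\zeta).
\]
Apply Lemma \ref{transfer} to $A_t$ and $\Sigma\cap[1,t]$, then apply Lemma \ref{cover}, and sum over $t$.
\end{proof}

\begin{corollary}\label{many}
The probability that $\#(\Gamma\cap[1,B])\ge3H^2$ is $\lesssim\ell$ for a clean start. It is $\lesssim\omega^2\eta$ for a uniform start in which $V$ has at most $M$ entries.
\end{corollary}

\begin{proof}
There are at most $2^B$ sets $\Sigma$ to consider. If $\Gamma\cap[1,B]$ contains $H$ consecutive integers, truncate it at the last of them and use the second bound of Proposition \ref{pattern}. This gives $\omega^2\eta/\rho=\eta/\ell\le\ell$ in the first situation, and $\omega^2\eta$ in the second.

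Otherwise, $\Sigma=\Gamma\cap[1,B]$ consists of more than $3H$ maximal runs of consecutive integers. Each gap between runs contributes a factor at most $\omega^{-\beta}$ to $w(\Sigma)$. By \eqref{H}, $w(\Sigma)\le\omega N^{-3}\le\eta$, and the first bound of Proposition \ref{pattern} applies.
\end{proof}

The last estimate of this section will be used to maintain \eqref{sparse}.

\begin{proposition}\label{visit}
For a clean start, an arc $L$ of length $\ell_1$, and $HT\le s\le BT$, we have $\PP(x_s\in L)\lesssim\omega\ell_1$.
\end{proposition}

\begin{proof}
If $x_s\in L$, then $g^sz$ lies in the concentric arc $2L$. For $\zeta'\in\R$, let $t(\zeta')$ be the smallest integer $t\ge0$ with $\eta|Dg^s(\zeta')|\le\ell_1D_t(\zeta')$. We have $t(\zeta')\le s/T$ because $\eta\omega\le\ell_1$, and $t(\zeta')\ge1$ by \eqref{H}. Minimality and $\eta\le\ell^2$ give
\begin{equation}\label{long}
|Dg^s(\zeta')|/D_{t(\zeta')}(\zeta')\ge\ell_1/(\eta\omega)\ge1/\rho .
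\end{equation}

Fix the values of $t=t(z)$ and of $\Sigma=\Gamma\cap[1,t]$; there are boundedly many choices. Let $A$ be the set of $\zeta'$ such that $t(\zeta')=t$, $g^s\zeta'\in2L$, and $d_b(\zeta')\le2R\rho$ for all $b\in\Sigma$. By (F1), each $\zeta\in A^t$ satisfies $g^s\zeta\in CL$, belongs to $\bigcap_{b\in\Sigma}S_b$, and satisfies \eqref{long} with this $t$ up to a constant factor.

Take the cover given by Lemma \ref{cover}, or the single interval $I$ if $\Sigma$ is empty. If an interval $J$ of the cover meets $A^t$, then $|g^sJ|\ge c$. For a $b_p$-interval this follows from \eqref{long}, (F1) and $b_p\le t$. For $I$ it follows from \eqref{H}. By (F1), the points with $g^s\zeta\in CL$ then form a fraction at most $C\ell_1$ of $J$. Since $w(\Sigma)\le\omega$, Lemma \ref{transfer} gives the result.
\end{proof}

\section{Returns to clean times}

In this section and the next we take
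\[
B_0:=3H^3,\qquad B_1:=H+3H^2+\lceil3/\beta\rceil,\qquad B:=B_0+B_1 .
\]

\begin{lemma}\label{trial}
Assume \eqref{sparse}.
\begin{itemize}
\item[(a)] For a uniform start, with probability $\lesssim\omega^{-3}$ time $0$ is not clean or one of the first $B$ blocks is stale.
\item[(b)] For a clean start, with probability $\lesssim\ell$ none of the times $T,2T,\dots,B_0T$ is clean.
\item[(c)] For a clean start and $B_1\le b\le B$, block $b$ is stale with probability $\lesssim\omega^{-2}$.
\end{itemize}
\end{lemma}

\begin{proof}
In (a), Lemma \ref{marks} shows that some index in $[1,B]$ is marked. If $b$ is the first one, then $\mathcal A_{\{b\}}$ occurs, and $w(\{b\})=\omega^{-3}$.

In (b), apply Lemma \ref{marks}(b) with $a=H,2H,\dots,3H^3$. This gives $3H^2$ distinct elements of $\Gamma\cap[1,B]$, and we use Corollary \ref{many}.

In (c), we have $b\in\Gamma$. By Corollary \ref{many} and $\ell\le\omega^{-2}$, we may assume that $\Sigma=\Gamma\cap[1,b]$ has fewer than $3H^2$ elements. Then at least $3/\beta$ indices of $(b_*,b]$ are outside $\Sigma$. Hence $w(\Sigma)\le\omega\cdot\omega^{-3}$, and Proposition \ref{pattern} applies.
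\end{proof}

We now specify the exploration. Let $m:=\lfloor N^\kappa\rfloor$, where $\kappa>0$ is small. We follow $m$ orbits. Each is abandoned at the first time $\sigma$ at which either $\sigma=K$, or some arc of length $\ell_1$ contains more than $m$ of the points $x_0,\dots,x_\sigma$.

Each record has at most $m+1+T\le2m$ entries in any such arc. So \eqref{sparse} holds with $M=2m^2$ at every time up to $\sigma$. The exponents hidden in $\lesssim$ do not depend on $\kappa$. We can therefore fix $\kappa$ so small that all the hidden factors, even multiplied by $BT$, are at most $\omega$.

\begin{proposition}\label{fresh}
For each of the $m$ orbits, conditionally on the earlier ones,
\[
\PP(\sigma<K)\le N^{-c},\qquad\PP(\text{step $s$ is stale})\le N^{-c}\quad\text{for every }0\le s\le K .
\]
\end{proposition}

\begin{proof}
Call $a\ge0$ \emph{good} if $aT\le\sigma$ and time $aT$ is clean. This event belongs to $\F_{aT}$, and on it the estimates for a clean start apply at time $aT$.

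By Lemma \ref{trial}(a),(b), the following holds outside an event of probability at most $\omega^{-2}+(K+1)\ell\omega\le N^{-c}$: the index $0$ is good, the first $B$ blocks are fresh, and each good $a$ is followed by a clean time $a'T$ with $a<a'\le a+B_0$. Considering the largest good $a$ with $aT\le s$, we see that then
\begin{equation}\label{dense}
\text{for each $s\le\sigma$ there is a good $a$ with }aT\le s<(a+B_0)T .
\end{equation}

Fix a cover of the circle by at most $2/\ell_1$ arcs of length $\ell_1$, such that every arc of that length lies in the union of two of them. Let $L$ be one of these arcs. Let $\iota_a$ be the indicator that $a$ is good and that $x_s\in L$ for some $s\in[(a+H)T,(a+H+B_0)T)$. It is $\F_{(a+B)T}$-measurable, and Proposition \ref{visit} gives $\EE[\iota_a\mid\F_{aT}]\le\omega^2\ell_1$.

By \eqref{scales}, $(K+1)\omega^2\ell_1\le1$. Summing over $a\le K/T$ in one residue class modulo $B$ and conditioning successively, we obtain $\EE\exp(\sum\iota_a)\le e^2$. By Markov's inequality,
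\[
\PP\Big(\sum_a\iota_a>B\log^2N\Big)\le Be^{2-\log^2N}.
\]
We may thus discard this event for all the arcs $L$.

By \eqref{dense}, each $s\in[HT,\sigma]$ belongs to the time window of some good $a$. Hence each $L$ contains at most $HT+B_0TB\log^2N\le m/2$ of the points $x_0,\dots,x_\sigma$. It follows that $\sigma=K$, which proves the first bound.

Finally, let step $s\le K$ belong to block $b$. The case $b\le B$ has been treated above. Otherwise, apply \eqref{dense} to the time $(b-B_1)T\le K$. It gives a good $a$ with $B_1\le b-a\le B$. There are at most $B$ possible values of $a$. For each of them, Lemma \ref{trial}(c) bounds by $\omega^{-1}$ the probability that $a$ is good and block $b$ is stale.
\end{proof}

\section{Quenched estimates and proof of Theorem \ref{thA}}

The annealed errors above are not summable in $N$. The next lemma gives much smaller exceptional probabilities, by sampling many orbits of the same map.

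\begin{lemma}\label{sample}
Let $\Psi\colon E_N^{K+1}\to[-1,1]$. Suppose that for each of the $m$ orbits, conditionally on the earlier ones, $\EE\Psi(x_0,\dots,x_K)\le a$. Then, with probability at least $1-2e^{-\sqrt m/8}$,
\[
\int\Psi\big(x,f_N(x),\dots,f_N^K(x)\big)\,d\Leb_N(x)\le a+N^{-c}.
\]
\end{lemma}

\begin{proof}
Let $\Psi_i$ be the value of $\Psi$ on the $i$th orbit. Put $Z_i=\Psi_i$ if this orbit is followed up to time $K$, and $Z_i=1$ otherwise. Then $Z_i\ge\Psi_i$, and $Z_i$ is known when the orbit is abandoned. By Proposition \ref{fresh}, its conditional expectation is at most $a':=a+2N^{-c}$. With $u=m^{-1/4}$, Azuma's inequality gives
\[
\PP\Big(\frac1m\sum_i\Psi_i>a'+u\Big)\le e^{-\sqrt m/8}.
\]
On the other hand, given $f$, the $\Psi_i$ are independent, and their mean is the integral in the statement. If that integral exceeds $a'+2u$, the last event has conditional probability at least $1/2$, by Hoeffding's inequality. Fubini's theorem concludes the proof, after decreasing $c$.
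\end{proof}

\begin{proof}[Proof of Theorem \ref{thA}]
All expectations are conditional on the earlier orbits. By \eqref{fg}, we may replace $\mu_f$ by $\mu_g$. Put $\phi_q(x):=e^{2\pi iqx}$ for $q\in\Z\setminus\{0\}$. By Parseval's identity, any two probabilities on the circle satisfy
\begin{equation}\label{pars}
\W(\pi,\pi')^2\le\sum_{q\ne0}q^{-2}|\pi(\phi_q)-\pi'(\phi_q)|^2 .
\end{equation}

Let $s_0\le s\le K$. By Proposition \ref{fresh}, the $s_0$ steps before time $s$ are all fresh, except with probability $s_0N^{-c}$. Coupling with the reference chain from time $s-s_0$ and using Lemma \ref{mix}, we get
\begin{equation}\label{cond}
\EE\,\big|\EE[\phi_q(x_s)\mid\F_{s-s_0}]-\mu_g(\phi_q)\big|\le C|q|N^{-c}.
\end{equation}
For $s\le s_0$ we couple from time $0$ instead. Altogether,
\[
|\EE\phi_q(x_k)-\mu_g(\phi_q)|\le C\vartheta^k+C|q|N^{-c}\qquad\text{for all }k\le K .
\]
Apply Lemma \ref{sample} to the real and imaginary parts of $\pm\phi_q(x_k)$, for all $k\le K$ and $0<|q|\le N$. The same bound then holds for $(f_N^k)_*\Leb_N$ in place of the law of $x_k$. Inserting it in \eqref{pars}, and using the trivial bound $2$ when $|q|>N^c$, we obtain (i).

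By \eqref{cond}, the variables $\phi_q(x_s)-\mu_g(\phi_q)$ at times at least $s_0$ apart have inner product $O(|q|N^{-c})$. Hence
\[
\EE\,|e_k(x_0)(\phi_q)-\mu_g(\phi_q)|^2\le Cs_0/k+C\min(1,|q|N^{-c}).
\]
By \eqref{pars}, $\EE\,\W(e_k(x_0),\mu_g)^2\le Cs_0/k+N^{-c}$. Since $s_0=O(\log N)$, Lemma \ref{sample} applied to $\Psi=\W(e_k(x_0),\mu_g)^2$ gives (ii).

If $x_0,\dots,x_K$ are not distinct, then $x_K$ equals an earlier point, so step $K$ is stale. Proposition \ref{fresh} and Lemma \ref{sample}, applied to the indicator of a repetition, give (iii).

We have used Lemma \ref{sample} at most $CN^2$ times, so the total exceptional probability is less than $N^{-2}$.
\end{proof}

\section{Large deviations and proof of Theorem \ref{thB}}

We now use Section 4 with a different exploration. Let $B$ be a large integer, chosen below, and put $k_1:=BT$. We follow a fixed number $m:=\lceil8/(r\eps)\rceil$ of orbits, each for exactly $k_1$ steps. The list $V$ then has at most $M=O(\log N)$ entries, so $\lesssim$ hides only powers of $\log N$. Put
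\[
Z_N:=\{x\in E_N:\ |e_{k_1}(x)(\phi)-\mu_g(\phi)|>\alpha/2\}.
\]
By \eqref{fg}, it suffices to bound $\#Z_N$.

\begin{lemma}\label{ld}
If $B$ is large enough, then for each orbit, conditionally on the earlier ones,
\[
\PP(x_0\in Z_N)\le N^{-1+3r\eps/4}.
\]
\end{lemma}

\begin{proof}
This is a uniform start. By Corollary \ref{many}, the set $\Sigma=\Gamma\cap[1,B]$ has fewer than $3H^2$ elements, except with probability $\lesssim\omega^2\eta\le N^{-1+r\eps/2+\eps/20}$.

Fix such a $\Sigma$. Let $A$ be the set of points at which the Birkhoff average of $\phi$ over $k_1$ iterates of $g$ differs from $\mu_g(\phi)$ by more than $\alpha/4$. If $x_0\in Z_N$, then $z\in A$ by \eqref{shadow}. On $A^B$ the difference is still greater than $\alpha/8$. Lemma \ref{transfer} and (F4) give
\[
\PP\big(x_0\in Z_N,\ \Gamma\cap[1,B]=\Sigma\big)\le C\omega^{3H^2}e^{-c'BT},
\]
where $c'$ and $H$ do not depend on $B$. Since $\omega=\Lambda^T$ and $T\asymp\log N$, we can choose $B$ so that this is at most $N^{-1}$ for large $N$. Summing over $\Sigma$ proves the lemma.
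\end{proof}

\begin{proof}[Proof of Theorem \ref{thB}]
Whether an initial point belongs to $Z_N$ is known once its orbit has been followed for $k_1$ steps. By Fubini's theorem and successive conditioning,
\[
\EE\big[(\#Z_N/N)^m\big]=\PP(\text{all $m$ initial points lie in }Z_N)\le N^{(-1+3r\eps/4)m}.
\]
Markov's inequality gives $\PP(\#Z_N>N^{r\eps})\le N^{-mr\eps/4}\le N^{-2}$.
\end{proof}

\section{Proof of Theorem \ref{main}}

Let $h:=\sum_{n\ge2}h_n$, with the $h_n$ as in \eqref{hn} and all coefficients independent. The series converges in $C^r$ uniformly in the coefficients. Hence the law $\PP$ of $h$ is a compactly supported probability on $C^r(\Sc,\R)$.

The set of $f\in\mathcal E^r$ for which the theorem fails is Borel. Indeed, $f\mapsto f_N$ is Borel, $f\mapsto\mu_f$ is continuous, and $\eps$ and the constants can be taken rational. Fix a $C^r$ circle map $f_0$ and put $f=f_0+h$. By Definition \ref{prev}, it suffices to show that for rational $1<\lambda<\Lambda$, the conclusions hold almost surely on the event
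\[
\Omega_{\lambda,\Lambda}:=\{\lambda<|f'|<\Lambda\text{ and }|f''|<\Lambda\text{ everywhere}\}.
\]

Fix a rational $\eps\in(0,1/(2r))$. For large $N$, let $n=n(N)$ be determined by (H1), and put $g:=f-h_n$. This map is independent of $h_n$. Since $\|h_n\|_{C^2}\to0$ uniformly in the coefficients, on $\Omega_{\lambda,\Lambda}$ the map $g$ satisfies (H0) for all large $N$.

Condition on $g$ and apply Theorem \ref{thA}. The probability that $g$ satisfies (H0) while one of (i)--(iii) fails for the grid $E_N$ is at most $N^{-2}$. By the Borel--Cantelli lemma, (i)--(iii) hold for all large $N$, almost surely on $\Omega_{\lambda,\Lambda}$.

In the same way, the conclusion of Theorem \ref{thB} holds almost surely for all large $N$, for each rational $\alpha>0$ and each $\phi$ of the form $\cos2\pi qx$ or $\sin2\pi qx$. Suppose that $k\ge N^{2r\eps}$ and that the points $x_s=f_N^s(x)$, $0\le s<k$, are distinct. We have
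\[
e_k(x)(\phi)=\frac1k\sum_{s<k}e_{k_1}(x_s)(\phi)+O(k_1/k).
\]
Because the $x_s$ are distinct, at most $N^{r\eps}$ of them are exceptional in the sense of Theorem \ref{thB}. Therefore
\[
|e_k(x)(\phi)-\mu_f(\phi)|\le\alpha+2N^{-r\eps}+O(N^{-2r\eps}\log N),
\]
uniformly in $x$ and $k$. Letting $\alpha\to0$ and using \eqref{pars}, we obtain (iv) with $2r\eps$ in place of $\eps$. Since $\eps$ can be taken arbitrarily small, the proof is complete. \qed

\end{document}
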